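\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ad}{\mathbf A}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\bz}{\mathbf z}
\newcommand{\ba}{\boldsymbol\alpha}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bxi}{\boldsymbol\xi}
\DeclareMathOperator{\Hilb}{Hilb}
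\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Quadratic points on hypersurfaces]{Quadratic points on hypersurfaces and\\ Manin's conjecture for the Hilbert square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's conjecture, with Peyre's constant and equidistribution, for the Hilbert scheme of two points on any smooth hypersurface over $\Q$ of degree $d\geq4$ in at least $40d^52^d$ variables. This counts the quadratic points of the hypersurface over all quadratic fields at once. The variety has Picard rank two, and its anticanonical class is big but not ample. The proof uses the circle method to count the lines on which the defining form acquires a quadratic factor.
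\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Quadratic points and Manin's conjecture}
Let $F\in\Z[x_1,\dots,x_n]$ be a non-singular form of degree $d\geq4$, let $X\subset\PP^{n-1}$ be the hypersurface $F=0$, and let
\[
Y=\Hilb^2(X)
\]
be the Hilbert scheme of its subschemes of length two. This is a smooth projective variety of dimension $2n-4$. Its rational points are the conjugate pairs of quadratic points of $X$, together with the subschemes supported on $X(\Q)$.

A point $y\in Y(\Q)$ spans a line, which corresponds to a primitive lattice $\Lambda_y\subset\Z^n$ of rank two. On this line $y$ is cut out by a primitive integral quadratic form $q_y\colon\Lambda_y\to\Z$, unique up to sign, which divides the restriction of $F$. We put
\begin{equation}\label{eq:heights}
L(y)=\det\Lambda_y,\qquad Q(y)=L(y)\|q_y\|,\qquad H(y)=L(y)^{n-d}Q(y)^{4-d},
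\end{equation}
where $\|q_y\|$ is the maximum of $|q_y|$ on the Euclidean unit circle of $\Lambda_y\otimes\R$. We show in \S\ref{s:prelim} that $H$ is an anticanonical height. Since $Y$ has Picard rank two, Manin's conjecture \cite{FMT}, in the form given by Peyre \cite{Pey95,Pey03}, predicts that $(c+o(1))B\log B$ rational points outside a suitable thin set have $H\leq B$, for an explicit constant $c$.

The study of this problem for Hilbert schemes goes back to Schmidt's count of quadratic points in projective space \cite{Schmidt}. Le Rudulier \cite{LeR} treated the Hilbert squares of $\PP^2$ and $\PP^1\times\PP^1$ and exhibited the thin sets that have to be removed. Sawin \cite{Sawin} examined such thin sets for higher-dimensional projective spaces, and Balestrieri, Destagnol, Lyczak, Park and Rome \cite{BDLPR} treated a family of non-split quadric surfaces. For hypersurfaces of higher degree, Skinner's extension \cite{Skinner} of Birch's theorem \cite{Birch} counts the points over one fixed quadratic field, but these give only a thin subset of $Y(\Q)$. We know of no earlier case of the conjecture for the Hilbert square of a hypersurface of degree at least four.

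To describe our thin set, define the rank of a form $G$ in $n$ variables by
\[
\rho(G)=n-\dim\{\bx\in\A^n:\nabla G(\bx)=0\},
\]
and let $\Sigma=\{\bu\in\A^n:\rho(\bu\cdot\nabla F)<n/2\}$. Let $Z$ be the set of $y\in Y(\Q)$ whose line either contains a rational point of $X$ or meets $\PP(\Sigma)$. It is thin by Lemma~\ref{lem:thin}. We write $\tau$ for the Tamagawa measure attached to $H$ on the adelic space $Y(\Ad)$; its definition is recalled in \S\ref{s:prelim}.

\begin{theorem}\label{thm:manin}
Let $F$ be a non-singular form of degree $d\geq4$ in $n$ variables, where
\begin{equation}\label{eq:n}
n\geq40d^52^d .
\end{equation}
Then for every continuous $\psi\colon Y(\Ad)\to\R$ we have, as $B\to\infty$,
\[
\sum_{\substack{y\in Y(\Q)\setminus Z\\H(y)\leq B}}\psi(y)
=\left(\frac{d}{(n-d)(2n-d(d-2))}\int_{Y(\Ad)}\psi\dd\tau+o(1)\right)B\log B .
\]
\end{theorem}

We check in Appendix~\ref{s:peyre} that for $\psi=1$ the leading constant is Peyre's. It is positive exactly when, for each prime $p$, the hypersurface has a point over an extension of $\Q_p$ of degree at most two. Some exceptional set is needed: if $X$ contains a rational line, then $H$ is bounded on the infinitely many points $y$ supported on that line. We have not optimised \eqref{eq:n}, and we do not treat $d\leq3$.

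\begin{corollary}\label{cor}
Under the hypotheses of Theorem~\ref{thm:manin}, the variety $Y$ satisfies the Hasse principle and weak approximation, and the theorem remains true when $Z$ is replaced by any larger thin set. In particular, the points defined over any one quadratic field contribute $o(B\log B)$ to the sum.
\end{corollary}

\subsection{Counting with two heights}
Theorem~\ref{thm:manin} comes from a finer result, in which $L$ and $Q$ are prescribed separately. Statements of this kind were proposed by Peyre \cite{Pey21}.

\begin{theorem}\label{thm:two}
Keep the hypotheses of Theorem~\ref{thm:manin}, and let $\eta\colon\R^2\to\R$ be continuous with compact support. Put
\[
I(\eta)=\iint\eta(l,k)\exp\big((n-d)l+(4-d)k\big)\dd l\dd k .
\]
If $Q_0\to\infty$ and $L_0^{d/2}/Q_0\to\infty$, then
\[
\sum_{y\in Y(\Q)\setminus Z}\psi(y)\,\eta\Big(\log\frac{L(y)}{L_0},\log\frac{Q(y)}{Q_0}\Big)
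=\Big(I(\eta)\int_{Y(\Ad)}\psi\dd\tau+o(1)\Big)L_0^{n-d}Q_0^{4-d}.
\]
\end{theorem}

The discriminant of $q_y$ can be as large as $L(y)^d$ in this range, so we do not work one field at a time. We instead choose a basis $\bu,\bv$ of $\Lambda_y$ and count solutions of the identity
\begin{equation}\label{eq:identity}
F(s\bu+t\bv)=q(s,t)h(s,t),
\end{equation}
where $q$ and $h$ are binary forms of degrees $2$ and $d-2$. The coefficients on the left are $d+1$ forms in $(\bu,\bv)$, of the type studied by Brandes \cite{Bra14}. As in Destagnol and Sofos \cite[\S3.1]{DS}, we write the count as the integral of Birch's exponential sum against a second sum which runs over the permitted values, here the products $qh$.

\subsection{Lines with a short vector}
The argument just described needs $\bu$ and $\bv$ to have comparable lengths. Let $\sk(y)\geq1$ be the ratio of the second successive minimum of $\Lambda_y$ to the first. Among all lattices of rank two, the proportion with ratio at least $K$ decays only like $1/K$. This is far too slow for the condition $q_y\mid F$ to be ignored, and we need the following uniform bound.

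\begin{theorem}\label{thm:cusp}
Keep the hypotheses of Theorem~\ref{thm:manin}. Every $y\in Y(\Q)\setminus Z$ satisfies $1\ll Q(y)\ll L(y)^{d/2}$. For all $L_0,Q_0>0$ and $K\geq1$, the number of $y\in Y(\Q)\setminus Z$ with
\[
L_0\leq L(y)<2L_0,\qquad Q_0\leq Q(y)<2Q_0,\qquad\sk(y)\geq K
\]
is $O(L_0^{n-d}Q_0^{4-d}K^{-1/2})$. The implied constants depend only on $F$.
\end{theorem}

Both parts of the definition of $Z$ are used in the proof. When the shortest vector is not too short we difference in boxes of unequal sizes, as do Schindler \cite{Schindler} and Brandes \cite{Bra21}. Otherwise we fix that vector and the form $q$. This leaves two equations of degrees $d$ and $d-1$, which we treat one degree at a time, as do Browning and Heath-Brown \cite{BHB17}.

\begin{notation}
We write $\e(x)=\exp(2\pi ix)$, and $\|x\|$ for the distance from a real number $x$ to $\Z$. For a form $g$ on a plane in $\R^n$, $\|g\|$ is the maximum of $|g|$ on the unit circle. Binary forms are identified with their vectors of coefficients, and
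\[
f_{\bu,\bv}(s,t)=F(s\bu+t\bv)=\sum_{i=0}^df_i(\bu,\bv)s^{d-i}t^i .
\]
We assume $d\geq4$ and \eqref{eq:n} throughout. Implied constants may depend on $F$ and on any weight functions that have been fixed.
\end{notation}

\section{The proof of Theorem~\ref{thm:manin}}

\subsection{Preliminary lemmas}\label{s:prelim}
The dimension count in our first lemma is that of \cite[Lem.~1]{BHB09}.

\begin{lemma}\label{lem:thin}
The set $\Sigma$ is a closed cone of dimension less than $n/2$. The pairs $(\bu,\bv)$ spanning a line that meets $\PP(\Sigma)$ lie on a variety of dimension at most $3n/2+1$. The set $Z$ is thin.
\end{lemma}

\begin{proof}
The cone $\{(\bu,\bx):\nabla(\bu\cdot\nabla F)(\bx)=0\}\subset\A^{2n}$ meets the diagonal only at the origin, by Euler's identity. It therefore has dimension at most $n$. The set $\Sigma$ consists of the $\bu$ over which its fibre has dimension greater than $n/2$, and it is closed because these fibres are cones. This proves the first claim. For the second, a pair is determined by a point $(s:t)\in\PP^1$, a vector $s\bu+t\bv\in\Sigma$, and one of $\bu,\bv$.

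It follows that the points of $Y$ whose line meets $\PP(\Sigma)$, or is not transverse to $X$, form a proper closed subset. Over its complement there are two covers, obtained by marking a point of $y$ or one of the other points where the line meets $X$. Their degrees are $2$ and $d-2\geq2$. They are irreducible, because the monodromy group of the line sections is the full symmetric group, as one sees by applying \cite[Ch.~III, \S1]{ACGH} to a smooth plane section of $X$. Every remaining point of $Z$ lifts to a rational point on one of these covers.
\end{proof}

Let $\bz=(\bu,\bv,q,h)$ be coordinates on $\A^{2n+d+2}$, and define
\[
E(\bz)=f_{\bu,\bv}-qh\in\A^{d+1},\qquad
\Omega=\{\bu\wedge\bv\neq0,\ q\neq0\},\qquad \T=\Omega\cap\{E=0\}.
\]
The points of $\T$ over $\Z$ or $\Z_p$ are the integral solutions of \eqref{eq:identity} with $\bu\wedge\bv$ and $q$ primitive. The group $\Gamma=\GL_2\times\mathbb G_m$ acts by
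\[
\bz\cdot(g,\lambda)=\big((\bu,\bv)g,\ \lambda\,q\circ g,\ \lambda^{-1}h\circ g\big).
\]

\begin{lemma}\label{lem:torsor}
The map $E$ is a submersion along $\T$, and $\T\to Y$ is a $\Gamma$-torsor. Let $\omega$ be the form on $\T$ defined by $\omega\wedge\mathrm dE_0\wedge\dots\wedge\mathrm dE_d=\mathrm d\bz$. Then $\Gamma$ acts on $\omega$ through the character
\[
\chi(g,\lambda)=(\det g)^{n-d}(\lambda\det g)^{4-d}.
\]
\end{lemma}

\begin{proof}
Varying $h$ shows that the image of the differential of $E$ contains all multiples of $q$. The roots of $q$ are smooth points of $X$, so for a general vector $\bx$ the binary form $\bx\cdot\nabla F(s\bu+t\bv)$ is coprime to $q$. Varying $\bu$ and $\bv$ in the direction $\bx$ gives $s$ and $t$ times this form, and these span the forms of degree $d$ modulo $q$. Thus $E$ is a submersion. A point of $\T$ above $y$ is a choice of a basis for its line and of an equation for $y$, so $\T$ is a torsor.

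The group multiplies $\mathrm d\bu\,\mathrm d\bv$, $\mathrm dq$, $\mathrm dh$ and $\bigwedge\mathrm dE_i$ respectively by
\[
(\det g)^n,\qquad\lambda^3(\det g)^3,\qquad\lambda^{1-d}(\det g)^{(d-1)(d-2)/2},\qquad(\det g)^{d(d+1)/2}.
\]
The product of the first three factors divided by the fourth is $\chi$.
\end{proof}

Let $\mathsf L$ and $\mathsf Q$ be the line bundles on $Y$ whose sections are the functions on $\T$ of weights $\det g$ and $\lambda\det g$. Lemma~\ref{lem:torsor} gives
\begin{equation}\label{eq:K}
-K_Y=(n-d)\mathsf L+(4-d)\mathsf Q .
\end{equation}
On $\T(\R)$ put $L=|\bu\wedge\bv|$ and $Q=L\|q\|$, where $q$ is viewed as a form on the span of $\bu,\bv$. These functions are multiplied by $|\det g|$ and $|\lambda\det g|$ under $\Gamma(\R)$, so $\Phi_\infty=L^{n-d}Q^{4-d}$ has weight $|\chi|$. By Gauss's lemma,
\[
Y(\Q_p)=\T(\Z_p)/\Gamma(\Z_p)\qquad\text{and}\qquad Y(\Q)=\T(\Z)/\Gamma(\Z),
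\]
and the actions are free. Let $\Phi_p$ be the function of weight $|\chi|_p$ on $\T(\Q_p)$ that equals $1$ on $\T(\Z_p)$. The norms $|\cdot|_\nu/\Phi_\nu$ define an adelic metric on $-K_Y$, whose height is the function $H$ in \eqref{eq:heights}.

Give $\Gamma(\Q_\nu)$ the Haar measure $|\det g|_\nu^{-2}|\lambda|_\nu^{-1}\dd g\dd\lambda$. The local measure $\tau_\nu$ attached to our metric is the quotient of the invariant measure $|\omega|_\nu/\Phi_\nu$ by this Haar measure. The Galois action on $\Pic(Y_{\overline\Q})\cong\Z^2$ is trivial (see Appendix~\ref{s:peyre}), so Peyre's measure is
\[
\tau=\tau_\infty\times\tau_{\mathrm{fin}},\qquad\tau_{\mathrm{fin}}=\prod_p(1-p^{-1})^2\tau_p .
\]
The product converges \cite{Pey95,Pey03}, since $Y$ is dominated by $X\times X$ and is therefore rationally connected. Finally, $\Gamma(\Z_p)$ has volume $(1-p^{-1})^2(1-p^{-2})$, so for continuous $\psi_p$ on $Y(\Q_p)$ we have
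\begin{equation}\label{eq:taup}
\int_{\T(\Z_p)}\psi_p\,|\omega|_p=(1-p^{-2})(1-p^{-1})^2\int_{Y(\Q_p)}\psi_p\dd\tau_p .
\end{equation}

\subsection{Conclusion of the proof of Theorem~\ref{thm:manin}}
We assume Theorems~\ref{thm:two} and~\ref{thm:cusp}, and we may take $\psi\geq0$. For integers $i\geq0$ and $j$, let $N_{i,j}$ be the sum of $\psi(y)$ over the $y\in Y(\Q)\setminus Z$ with
\[
-i-1<\log(H(y)/B)\leq-i,\qquad j\leq\log Q(y)<j+1 .
\]
Define $L_0$ and $Q_0$ by $\log Q_0=j$ and $L_0^{n-d}Q_0^{4-d}=B\exp(-i)$. With $\varkappa=d/(2n-d(d-2))$ we find that
\[
\log\frac{L_0^{d/2}}{Q_0}=\frac{d}{2(n-d)}\Big(\log B-i-\frac j\varkappa\Big).
\]
By Theorem~\ref{thm:cusp} we have $N_{i,j}\ll B\exp(-i)$, and $N_{i,j}=0$ unless $-O(1)\leq j\leq\varkappa\log B+O(1)$. Fix a large $J$. The terms with $i>J$ contribute $O(\exp(-J)B\log B)$. The terms with $j$ within $\sqrt{\log B}$ of $0$ or of $\varkappa\log B$ contribute $O(B\sqrt{\log B})$.

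For the other terms, $Q_0$ and $L_0^{d/2}/Q_0$ tend to infinity uniformly. Approximation from above and below extends Theorem~\ref{thm:two} to the indicator function of the parallelogram $-1<(n-d)l+(4-d)k\leq0$, $0\leq k<1$. Hence
\[
N_{i,j}=\Big(\frac{\exp(-i)-\exp(-i-1)}{n-d}\int\psi\dd\tau+o(1)\Big)B
\]
uniformly for these terms. There are $(\varkappa+o(1))\log B$ values of $j$. Summing, and then letting $J\to\infty$, proves the theorem. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
The measure $\tau$ has full support, so Theorem~\ref{thm:manin} shows that $Y(\Q)$ is dense in $Y(\Ad)$. A thin set is contained in a finite union of sets each of which reduces, for infinitely many $p$, into at most a fixed proportion less than $1$ of $Y(\mathbb F_p)$; see \cite[\S3.6]{Serre}. Its closure therefore has $\tau$-measure zero. Now apply the theorem to a function $\psi\geq0$ that equals $1$ on this closure and has arbitrarily small integral.
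\end{proof}

\section{The proof of Theorem~\ref{thm:two}}
Theorem~\ref{thm:cusp} is used in \S\ref{s:sieve} and \S\ref{s:end}. Its proof in \S\ref{s:cusp} needs nothing from this section except \S\ref{s:aux}.

\subsection{Auxiliary estimates}\label{s:aux}
For $\alpha\in\R/\Z$ and $N\geq1$ define
\[
\hh_N(\alpha)=\min_{r\in\Z,\ r\geq1}\big(r+N\|r\alpha\|\big).
\]
Summing over $r\leq R$, and then over dyadic $R$, gives
\begin{equation}\label{eq:meas}
\vol\{\alpha:\hh_N(\alpha)\leq R\}\leq\frac{2R^2}N,\qquad\int_0^1\hh_N(\alpha)^{-3}\dd\alpha\ll\frac1N .
\end{equation}

\begin{lemma}[Davenport {\cite[Lem.~12.6]{Dav}}]\label{lem:shrink}
Let $\ell_1,\dots,\ell_n$ be real linear forms with a symmetric coefficient matrix, and let $a>1$. Let $\mathcal N(z)$ count the $\bx\in\Z^n$ with $|\bx|_\infty<az$ and $\|\ell_l(\bx)\|<z/a$ for all $l$. Then $\mathcal N(z_2)\ll_n(z_2/z_1)^n\mathcal N(z_1)$ whenever $0<z_1\leq z_2\leq1$.
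\end{lemma}

The next two lemmas follow Birch \cite[\S\S2--3]{Birch}. We give proofs because we need unequal boxes, explicit dependence on the coefficients, and no logarithmic loss.

\begin{lemma}\label{lem:multi}
Let $G$ be an integral form of degree $2\leq k\leq d$ in $n$ variables, with coefficients $O(M)$, where $M\geq1$. Put $G_l(\bx_1,\dots,\bx_{k-1})=\partial_{\bx_1}\cdots\partial_{\bx_{k-1}}\partial G/\partial x_l$. Let $2\leq P_1\leq\dots\leq P_k$, and let $\mathcal N$ count the integral solutions of
\[
|\bx_j|_\infty<P_j\quad(j<k),\qquad\|\alpha G_l(\bx_1,\dots,\bx_{k-1})\|<1/P_k\quad(l\leq n).
\]
Then $\mathcal N\ll(P_1\cdots P_{k-1})^nW^{-\rho(G)}$, where
\[
W=\min\Big\{P_1,\ \big(\hh_{P_1\cdots P_k}(\alpha)/M\big)^{1/(k-1)}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $W'=cW$ for a small constant $c>0$. The bound is trivial if $W'<1$. Otherwise apply Lemma~\ref{lem:shrink} to each $\bx_j$ in turn, with $z_1/z_2=W'/P_j$. This is allowed because the current bound $\delta$ for $\|\alpha G_l\|$ is at most $1/P_k$, so that $z_2=(P_j\delta)^{1/2}\leq1$. We obtain $\mathcal N\ll\mathcal N'\prod_{j<k}(P_j/W')^n$, where $\mathcal N'$ counts the solutions of
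\[
|\bx_j|_\infty<W',\qquad\|\alpha G_l\|<W'^{\,k-1}/(P_1\cdots P_k).
\]
If one of these solutions had some $G_l\neq0$, then taking $r=|G_l|$ would give $\hh_{P_1\cdots P_k}(\alpha)\ll MW'^{\,k-1}$, which is false for small $c$. So they all lie on the cone $G_1=\dots=G_n=0$. Intersecting with the diagonal shows that this cone has codimension at least $\rho(G)$, and its degree is bounded. Hence $\mathcal N'\ll W'^{\,(k-1)n-\rho(G)}$.
\end{proof}

We call a smooth weight \emph{admissible} if its support and its derivatives of order at most $2n$ are $O(1)$.

\begin{lemma}\label{lem:weyl}
Let $w$ be an admissible weight, on $\R^n$ in part $(1)$ and on $\R^{2n}$ in part $(2)$.

$(1)$ Let $G$ be as in Lemma~\ref{lem:multi}, and let $\phi$ be a real polynomial with $\deg(\phi-\alpha G)<k$. For $P\geq1$ we have
\[
\sum_{\bx\in\Z^n}w(\bx/P)\e(\phi(\bx))\ll P^n\min\Big\{P,\ \big(\hh_{P^k}(\alpha)/M\big)^{1/(k-1)}\Big\}^{-\rho(G)/2^{k-1}}.
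\]

$(2)$ For $1\leq U\leq V$, $\ba\in\R^{d+1}$ and any real linear form $\ell$ we have
\[
\sum_{\bu,\bv\in\Z^n}w\Big(\frac\bu U,\frac\bv V\Big)\e\big(\ba\cdot f_{\bu,\bv}+\ell(\bu,\bv)\big)
\ll(UV)^n\Big(\prod_{i=0}^d\hh_{U^{d-i}V^i}(\alpha_i)^{-4}+U^{-n/2^{d-1}}\Big).
\]
\end{lemma}

\begin{proof}
After multiplying $P,U,V$ by a constant, we may assume that they are at least $2$ and that $w$ is supported in the open cube of side $1$ about the origin.

For $(1)$, call the sum $S$ and put $P_1=\dots=P_k=P$. After $k-1$ Weyl differencing steps the weight is still admissible and the phase is linear, with coefficients $\alpha G_l$. Poisson summation gives
\begin{equation}\label{eq:diff}
|P^{-n}S|^{2^{k-1}}\ll(P_1\cdots P_{k-1})^{-n}\sum_{|\bx_j|_\infty<P_j}\ \prod_{l=1}^n\big(1+P_k\|\alpha G_l\|\big)^{-2}.
\end{equation}
Fix $\bx_1,\dots,\bx_{k-2}$. Cut the range of $\bx_{k-1}$ into $O(1)$ cubes of side less than $P_{k-1}$, and cut $(\R/\Z)^n$ into cubes of side $1/\lceil2P_k\rceil$. If two vectors $\bx_{k-1}$ lie in one cube and their images $(\alpha G_l)_l$ lie in one cube, then their difference is counted in Lemma~\ref{lem:multi}. Summing over the cubes shows that the sum in \eqref{eq:diff} is $O(\mathcal N)$. This proves $(1)$.

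For $(2)$, fix $i$. If $i\geq1$, difference $d-i$ times in $\bu$ and $i-1$ times in $\bv$, and then sum over $\bv$. If $i=0$, difference $d-1$ times in $\bu$, and then sum over $\bu$. Taking $d-i$ derivatives of $F(s\bu+t\bv)$ in $\bu$ and $i$ derivatives in $\bv$ gives $s^{d-i}t^i$ times the corresponding derivative of $F$. So only $f_i$ contributes to the final linear phase, whose coefficients are $\alpha_iF_l$. We obtain \eqref{eq:diff} for the sum divided by $(UV)^n$, with $G=F$ and $\alpha=\alpha_i$, where $d-i$ of the $P_j$ equal $U$ and the others equal $V$. By Lemma~\ref{lem:multi}, this normalised sum is
\[
\ll\hh_{U^{d-i}V^i}(\alpha_i)^{-n/((d-1)2^{d-1})}+U^{-n/2^{d-1}}.
\]
Choose the $i$ for which $\hh_{U^{d-i}V^i}(\alpha_i)$ is largest, and note that $n/((d-1)2^{d-1})\geq4(d+1)$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Suppose that $V\geq1$ and $V^{1/(40d^3)}\leq U\leq V$. Uniformly in the binary form $c$, there are $O((UV)^{n-d(d+1)/2})$ integral pairs with $|\bu|\ll U$, $|\bv|\ll V$ and $f_{\bu,\bv}=c$.
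\end{lemma}

\begin{proof}
Majorise the box by an admissible weight and detect the equation by integrating over $\ba$. Then apply Lemma~\ref{lem:weyl}(2) and \eqref{eq:meas}. The last term in that lemma is acceptable, because \eqref{eq:n} gives $U^{-n/2^{d-1}}\leq V^{-2d^2}\leq(UV)^{-d^2}$.
\end{proof}

\subsection{The circle method}
For $T\geq2$, let $\T_T$ be the set of $\bz\in\Z^{2n+d+2}$ that lie in $\T(\Z_p)$ for every $p\leq T$.

\begin{proposition}\label{prop:circle}
Let $w$ be continuous with compact support on $\T(\R)$, and let $\varphi$ be locally constant on $\prod_{p\leq T}\T(\Z_p)$. If $A,A'\to\infty$ and $P^d=AA'$, then
\[
\sum_{\bz\in\T_T}\varphi(\bz)\,w\Big(\frac\bu P,\frac\bv P,\frac qA,\frac h{A'}\Big)
=\Big(c_T\int\varphi\prod_{p\leq T}|\omega|_p\int w\,|\omega|_\infty+o(1)\Big)P^{2n-2d}A^{4-d}.
\]
Here $c_T$ depends only on $F$ and $T$, and $c_T\to1$ as $T\to\infty$.
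\end{proposition}

The proof occupies this subsection and the next two. There are $O(A^3A'^{\,d-1})$ possible pairs $(q,h)$, and
\begin{equation}\label{eq:size}
P^{2n-d(d+1)}A^3A'^{\,d-1}=P^{2n-2d}A^{4-d}.
\end{equation}
By Lemma~\ref{lem:fibre}, the number of terms whose rescaled argument lies in a fixed compact set is at most a constant times \eqref{eq:size}. We may therefore extend $w$ to $\Omega(\R)$ and replace it by a uniform approximation. By linearity, we can assume that $w=w_1(\bu,\bv)w_2(q,h)$, with $w_1,w_2$ real, smooth and compactly supported where $\bu\wedge\bv\neq0$ and $q\neq0$. We can also assume that $\varphi=\varphi_1(\bu,\bv)\varphi_2(q,h)$ is the indicator function of a residue class contained in $\prod_{p\leq T}\Omega(\Z_p)$. The sum in the proposition then equals
\begin{equation}\label{eq:separate}
\int_{(\R/\Z)^{d+1}}S_1(\ba)\overline{S_2(\ba)}\dd\ba,
\end{equation}
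where
\begin{align*}
S_1(\ba)&=\sum_{\bu,\bv}\varphi_1(\bu,\bv)w_1(\bu/P,\bv/P)\,\e(\ba\cdot f_{\bu,\bv}),\\
S_2(\ba)&=\sum_{q,h}\varphi_2(q,h)w_2(q/A,h/A')\,\e(\ba\cdot qh).
\end{align*}

\subsection{The minor arcs}
Expanding $\varphi_1$ in additive characters and applying Lemma~\ref{lem:weyl}(2) gives
\begin{equation}\label{eq:S1}
S_1(\ba)\ll P^{2n}\Big(\prod_{i=0}^d\hh_{P^d}(\alpha_i)^{-4}+P^{-2d^2}\Big).
\end{equation}
This holds for any periodic $\varphi_1$ and any smooth compactly supported $w_1$. Fix $R\geq1$, and let $\mathfrak M(R)$ be the set on which $\hh_{P^d}(\alpha_i)\leq R$ for every $i$. By \eqref{eq:meas}, \eqref{eq:size} and the trivial bound $S_2\ll A^3A'^{\,d-1}$, its complement contributes
\begin{equation}\label{eq:minor}
\ll(R^{-1}+P^{-1})P^{2n-2d}A^{4-d}
\end{equation}
to \eqref{eq:separate}.

\subsection{The major arcs}
For large $P$, the points of $\mathfrak M(R)$ are uniquely of the form $\ba=\bxi+\bg/P^d$, where $\xi_i\in\Q/\Z$ has order $r_i$ and $r_i(1+|\gamma_i|)\leq R$. All three of $P,A,A'$ tend to infinity. Splitting into residue classes and taking Riemann sums therefore gives, uniformly on this set,
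\begin{equation}\label{eq:limit}
\frac{S_1(\ba)\overline{S_2(\ba)}}{P^{2n}A^3A'^{\,d-1}}\longrightarrow C(\bxi)J(\bg).
\end{equation}
Here $C(\bxi)$ is the mean value of the periodic function $\varphi(\bz)\e(\bxi\cdot E(\bz))$, and
\[
J(\bg)=\int w(\bz)\e(\bg\cdot E(\bz))\dd\bz .
\]
Each of $C$ and $J$ is the product of a factor coming from $S_1$ and a bounded factor. Let $P\to\infty$ in \eqref{eq:S1}, first with $\bg=0$ and a weight of non-zero integral, and then with $\bxi=0$ and $\varphi_1=1$. This shows that
\[
C(\bxi)\ll\prod_ir_i^{-4},\qquad J(\bg)\ll\prod_i(1+|\gamma_i|)^{-4}.
\]
Hence $\mathfrak S=\sum_{\bxi}C(\bxi)$ and $\mathfrak J=\int J(\bg)\dd\bg$ converge absolutely. Combining \eqref{eq:minor} with \eqref{eq:limit} and letting $R\to\infty$, we see that \eqref{eq:separate} is $(\mathfrak S\mathfrak J+o(1))P^{2n-2d}A^{4-d}$.

By Fourier inversion, $\mathfrak J$ is the density at $0$ of the image of $w(\bz)\dd\bz$ under $E$. This equals $\int w\,|\omega|_\infty$, by Lemma~\ref{lem:torsor}. Similarly $\mathfrak S=\prod_p\sigma_p$, where
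\[
\sigma_p=\lim_{k\to\infty}p^{k(d+1)}\vol\{\bz\in D_p:E(\bz)\equiv0\bmod p^k\}.
\]
Here $D_p$ is our residue class if $p\leq T$, and is $\Z_p^{2n+d+2}$ otherwise. For $p\leq T$, Lemma~\ref{lem:torsor} shows that $\sigma_p$ is the $|\omega|_p$-measure of $D_p\cap\T(\Z_p)$. Put $c_T=\prod_{p>T}\sigma_p$. This is a tail of the absolutely convergent Euler product obtained when no congruence condition is imposed, so $c_T\to1$. This proves Proposition~\ref{prop:circle}. \qed

\subsection{Imprimitive and exceptional solutions}\label{s:sieve}

\begin{lemma}\label{lem:sieve}
In the sum of Proposition~\ref{prop:circle}, the number of non-zero terms for which $\bz\notin\T(\Z)$, or for which $\bz$ lies above $Z$, is $O((T^{-1}+o(1))P^{2n-2d}A^{4-d})$. The implied constant is independent of $T$.
\end{lemma}

\begin{proof}
Both $q$ and $h$ have degree at least two. By Hilbert's irreducibility theorem, there are $o(A^3A'^{\,d-1})$ pairs $(q,h)$ for which $qh$ has a zero in $\PP^1(\Q)$. There are $\ll\sum_{p>T}(A/p)^3\ll A^3/T$ non-zero forms $q$ divisible by a prime $p>T$. Lemma~\ref{lem:fibre} disposes of both cases. By Lemma~\ref{lem:thin}, there are $O(P^{3n/2+1})$ pairs $(\bu,\bv)$ whose line meets $\PP(\Sigma)$, and this is $o(P^{2n-d(d+1)})$.

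It remains to count the solutions above some $y\notin Z$ for which $q$ is primitive and $\Lambda'=\Z\bu+\Z\bv$ has index $j>1$ in $\Lambda_y$. Since $\bz\in\T_T$, we have $j>T$. The restriction of $q_y$ to $\Lambda'$ is $\mu q$ for an integer $\mu$, and $\mu\mid j^2$ because $j\Lambda_y\subset\Lambda'$. Thus
\[
L(y)\asymp P^2/j,\qquad A/j\ll Q(y)\ll jA .
\]
By Theorem~\ref{thm:cusp}, there are $O((P^2/j)^{n-d}(A/j)^{4-d}\log j)$ such points $y$. Each $\Lambda_y$ has at most $j^2$ sublattices of index $j$. Each sublattice has $O(1)$ bases allowed by the support of $w$, and then $(q,h)$ is determined up to sign. The total is
\[
\ll P^{2n-2d}A^{4-d}\sum_{j>T}j^{2d-n-1}\ll P^{2n-2d}A^{4-d}/T. \qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:two}}\label{s:end}
By Theorem~\ref{thm:cusp} with $K=1$, we may approximate $\psi$ uniformly. So we can assume that $\psi=\psi_\infty\psi_{\mathrm{fin}}$, where $\psi_{\mathrm{fin}}$ is locally constant and depends on finitely many primes.

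The \emph{shape} of $(\bu,\bv)$ is its Gram matrix, scaled to have determinant $1$. The group $\Gamma(\Z)$ acts properly on shapes, and the shapes whose ratio of successive minima is at most $K$ are compact modulo this action. Fix $K$, and choose a continuous function $\varrho\geq0$ of the shape, with compact support, such that
\[
\theta=\sum_{\gamma\in\Gamma(\Z)}\varrho(\,\cdot\,\gamma)
\]
is at most $1$ everywhere and equals $1$ when $\sk\leq K$. By Theorem~\ref{thm:cusp}, inserting the factor $\theta(y)$ changes the sum in Theorem~\ref{thm:two} by $O(K^{-1/2}L_0^{n-d}Q_0^{4-d})$.

The function $w=\psi_\infty\,\eta(\log L,\log Q)\,\varrho$ has compact support on $\T(\R)$. Put
\[
P=L_0^{1/2},\qquad A=Q_0,\qquad A'=L_0^{d/2}/Q_0,
\]
so that $A,A'\to\infty$ and \eqref{eq:size} equals $L_0^{n-d}Q_0^{4-d}$. Since $Y(\Q)=\T(\Z)/\Gamma(\Z)$, the modified sum unfolds to
\[
\sum_{\substack{\bz\in\T(\Z)\\ \bz\text{ not above }Z}}\psi_{\mathrm{fin}}(\bz)\,w\Big(\frac\bu P,\frac\bv P,\frac qA,\frac h{A'}\Big).
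\]
Apply Proposition~\ref{prop:circle} and Lemma~\ref{lem:sieve} with $\varphi=\psi_{\mathrm{fin}}$, and then let $T\to\infty$. By \eqref{eq:taup}, the last sum divided by $L_0^{n-d}Q_0^{4-d}$ tends to
\begin{equation}\label{eq:almost}
\frac1{\zeta(2)}\int\psi_{\mathrm{fin}}\dd\tau_{\mathrm{fin}}\int_{\T(\R)}w\,|\omega|_\infty .
\end{equation}

We compute the real integral fibre by fibre over $Y(\R)$. In each fibre choose a base point with $\bu,\bv$ orthonormal and $\|q\|=1$. Its translate by $(g,\lambda)$ has $L=|\det g|$ and $Q=|\lambda\det g|$. With $l=\log L$ and $k=\log Q$, we may identify $\Gamma(\R)/\Gamma(\Z)$ with $\R^2\times\SL_2(\R)/\SL_2(\Z)$. The Haar measure becomes $\mathrm dl\dd k\dd m$, where $m$ is the measure on $\SL_2(\R)$ given by $\mathrm dg/\mathrm d(\det g)$. It is classical that $\SL_2(\R)/\SL_2(\Z)$ has $m$-volume $\zeta(2)$. From the definition of $\tau_\infty$ we get
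\[
\int_{\T(\R)}w\,|\omega|_\infty=I(\eta)\int\psi_\infty\dd\tau_\infty\int_{\SL_2(\R)/\SL_2(\Z)}\theta\dd m .
\]
The last integral tends to $\zeta(2)$ as $K\to\infty$. Hence \eqref{eq:almost} tends to $I(\eta)\int\psi\dd\tau$, as required. \qed

\section{The proof of Theorem~\ref{thm:cusp}}\label{s:cusp}

\subsection{An auxiliary estimate}

\begin{lemma}\label{lem:pair}
Let $V\geq1$ and $M=V^{1/(40d)}$. For $k\in\{d-1,d\}$, let $g_k\in\Z[\bv]$ have degree $k$ and a leading form of rank at least $n/2$, and suppose that its terms of degree $j$ have coefficients $O(MV^{k-j})$. Then
\[
\#\{\bv\in\Z^n:|\bv|\ll V,\ g_d(\bv)=g_{d-1}(\bv)=0\}\ll V^{n-2d+5/4}.
\]
\end{lemma}

\begin{proof}
Put $\Delta=1/(20d)$ and $P=V^{1-3\Delta}$, so that $M=V^{\Delta/2}$. For a suitable admissible weight $w$, the count is at most $\int_0^1\int_0^1|S(\alpha,\beta)|\dd\alpha\dd\beta$, where
\[
S(\alpha,\beta)=\sum_{\bv}w(\bv/V)\,\e\big(\alpha g_d(\bv)+\beta g_{d-1}(\bv)\big).
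\]
Consider an application of Lemma~\ref{lem:weyl}(1) to the leading form of $g_d$ or $g_{d-1}$, in a box of side at least $P$. If the value of $\hh$ exceeds $V^\Delta$, then the lemma improves on the trivial bound by a factor
\begin{equation}\label{eq:saving}
\ll V^{-\Delta n/(d2^{d+1})}\leq V^{-d^3}.
\end{equation}
In particular $S\ll V^{n-d^3}$ unless $\hh_{V^d}(\alpha)\leq V^\Delta$.

In the latter case write $\alpha=a/r+\vartheta$, with $r\leq V^\Delta$ and $|\vartheta|\leq V^{\Delta-d}$. Fix an admissible $w_0\geq0$ that equals $1$ near the origin. Replace $\bv$ by $\bv+r\bx$ and average over $\bx$ with the weight $w_0(\bx/P)$. Since $g_d(\bv+r\bx)\equiv g_d(\bv)\bmod r$, we obtain
\[
S\ll P^{-n}\sum_{|\bv|\ll V}\Big|\sum_{\bx}w_\bv(\bx/P)\,\e\big(\beta g_{d-1}(\bv+r\bx)\big)\Big|,
\]
where
\[
w_\bv(\bx)=w_0(\bx)\,w\Big(\frac{\bv+rP\bx}V\Big)\,\e\big(\vartheta g_d(\bv+rP\bx)\big).
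\]
This weight is admissible, because $rP/V\leq V^{-2\Delta}$ and the derivatives of order $j\geq1$ of its phase are $O(V^\Delta M(rP/V)^j)=O(1)$. The leading part of the phase of the inner sum is $r^{d-1}\beta$ times the leading form of $g_{d-1}$. By \eqref{eq:saving}, we therefore have $S\ll V^{n-d^3}$ unless $\hh_{P^{d-1}}(r^{d-1}\beta)\leq V^\Delta$.

Multiplication by $r^{d-1}$ preserves the measure on $\R/\Z$. By \eqref{eq:meas}, the remaining pairs $(\alpha,\beta)$ have measure
\[
\ll V^{2\Delta-d}\cdot V^{2\Delta}P^{1-d}=V^{1-2d+(3d+1)\Delta}\leq V^{5/4-2d}.
\]
On this set we use the trivial bound $S\ll V^n$.
\end{proof}

\subsection{Completion of the proof}
Let $y\in Y(\Q)\setminus Z$ have $L(y)\asymp L_0$ and $Q(y)\asymp Q_0$. Choose a basis of $\Lambda_y$ attaining its successive minima, and let $1\leq U\leq V$ be the powers of $2$ such that these minima lie in $[U,2U)$ and $[V,2V)$. Then $UV\asymp L_0$ and $V/U\asymp\sk(y)$. Adding multiples of the first vector to the second, we obtain at least $V/U$ bases $\bu,\bv$ with
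\begin{equation}\label{eq:uv}
|\bu|\ll U,\qquad|\bv|\ll V,\qquad\bu\notin\Sigma .
\end{equation}

Each such basis gives an integral solution of \eqref{eq:identity}. Here $\|q\|\asymp Q_0/L_0$, and $\|q\|\|h\|\ll\|qh\|\ll1$. For a form $g$ of degree $k$ on the plane of $\bu,\bv$, the coefficient of $s^{k-i}t^i$ in $g(s\bu+t\bv)$ is $O(\|g\|U^{k-i}V^i)$. Thus the coefficients of $q$ and $h$ satisfy
\begin{equation}\label{eq:coeff}
q_i\ll Q_0(V/U)^{i-1},\qquad h_i\ll(L_0/Q_0)U^{d-2-i}V^i .
\end{equation}
As $y\notin Z$, we have $q_0h_0=F(\bu)\neq0$. So the bounds in \eqref{eq:coeff} are $\gg1$ for $i=0$, and hence for all $i$. In particular
\begin{equation}\label{eq:range}
V/U\ll Q_0\ll U^{d-1}V\ll L_0^{d/2},
\end{equation}
which proves the first assertion of the theorem. It also follows that \eqref{eq:coeff} allows
\begin{equation}\label{eq:choices}
O(Q_0^3)\text{ forms }q\qquad\text{and}\qquad O(L_0^{d(d-1)/2}Q_0^{1-d})\text{ forms }h .
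\end{equation}

For $U,V$ satisfying $UV\asymp L_0$ and \eqref{eq:range}, let $\mathcal R$ be the number of integral solutions of \eqref{eq:identity}, \eqref{eq:uv} and \eqref{eq:coeff} with $q$ irreducible. We claim that
\begin{equation}\label{eq:claim}
\mathcal R\ll L_0^{n-d}Q_0^{4-d}(V/U)^{1/2}.
\end{equation}
This suffices. The number of points $y$ with these $U,V$ is at most $\mathcal RU/V$, and for given $L_0$ each dyadic value of $V/U\gg K$ comes from $O(1)$ pairs $(U,V)$. Summing over these values gives the theorem.

If $U\geq V^{1/(40d^3)}$, then \eqref{eq:choices} and Lemma~\ref{lem:fibre} give
\[
\mathcal R\ll Q_0^3\cdot L_0^{d(d-1)/2}Q_0^{1-d}\cdot L_0^{n-d(d+1)/2}=L_0^{n-d}Q_0^{4-d}.
\]

Now suppose that $U<V^{1/(40d^3)}$. Fix $\bu$ and $q$, and let $D=q_1^2-4q_0q_2$, which is not a square. Evaluating \eqref{eq:identity} at $(s,t)=(-q_1+\sqrt D,2q_0)$ gives $F(\bx+\sqrt D\,\bu)=0$, where $\bx=2q_0\bv-q_1\bu$. Hence $\bv$ is a common zero of the integral polynomials
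\[
g_d(\bv)=\sum_{j\text{ even}}\frac{D^{j/2}}{j!}(\partial_\bu^jF)(\bx),\qquad
g_{d-1}(\bv)=\sum_{j\text{ odd}}\frac{D^{(j-1)/2}}{j!}(\partial_\bu^jF)(\bx).
\]
Their leading forms are $(2q_0)^dF$ and $(2q_0)^{d-1}\bu\cdot\nabla F$. Both have rank at least $n/2$, since $\bu\notin\Sigma$. By \eqref{eq:coeff} and \eqref{eq:range},
\[
q_0\ll U^d,\qquad\big(|q_1|+|D|^{1/2}\big)|\bu|\ll U^dV .
\]
So the terms of degree $j$ in $g_k$ have coefficients $O(U^{d^2}V^{k-j})$, and $U^{d^2}\leq V^{1/(40d)}$. Lemma~\ref{lem:pair} applies, and $h$ is determined by $\bu,\bv,q$. Therefore $\mathcal R\ll U^nQ_0^3V^{n-2d+5/4}$. Using \eqref{eq:range} once more, we conclude that
\[
\frac{\mathcal R}{L_0^{n-d}Q_0^{4-d}}\ll Q_0^{d-1}U^dV^{5/4-d}\ll U^{d^2}V^{1/4}\ll(V/U)^{1/2}.
\]
This proves \eqref{eq:claim} and Theorem~\ref{thm:cusp}. \qed

\appendix

\section{Peyre's constant for the Hilbert square}\label{s:peyre}
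In Picard rank two, the constant predicted in \cite{Pey95,Pey03} is $\alpha(Y)\beta(Y)$ times the $\tau$-measure of the closure of $Y(\Q)$ in $Y(\Ad)$. That closure is all of $Y(\Ad)$, by Corollary~\ref{cor}. The other factors are
\[
\alpha(Y)=\int_{\mathrm{Eff}(Y)^\vee}\exp\big(\langle K_Y,x\rangle\big)\dd x,\qquad\beta(Y)=\#H^1(\Q,\Pic(Y_{\overline\Q})),
\]
where the measure gives the dual of $\Pic(Y)$ covolume one.

\begin{lemma}
The classes $\mathsf L$ and $\mathsf Q$ form a basis of $\Pic(Y_{\overline\Q})$. The effective cone is generated by $\mathsf Q$ and $d\mathsf L-2\mathsf Q$.
\end{lemma}

\begin{proof}
The universal subscheme is a double cover of $Y$, namely the blow-up of $X\times X$ along the diagonal. By the Lefschetz theorem, the classes on it fixed by the involution have as a basis $\mathcal O(1,1)$ and the exceptional divisor $\mathsf E$. The Pl\"ucker class $\mathsf L$ pulls back to $\mathcal O(1,1)-\mathsf E$. The discriminant of $q$ is a section of $2\mathsf Q$ defining the branch divisor, so $\mathsf Q$ pulls back to $\mathsf E$. Pull-back is injective, because the Picard group of a rationally connected variety is torsion-free. This proves the first claim.

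The discriminants of $q$ and $h$ are non-zero sections of $2\mathsf Q$ and $(d-3)(d\mathsf L-2\mathsf Q)$. It remains to show that no effective class lies outside the cone they generate.

We first bound the dimension of $\{E=0\}\setminus\T$. For $\ba\neq0$, the cone $\nabla(\ba\cdot f_{\bu,\bv})=0$ meets the subspace $\{(c_1\bx,c_2\bx)\}$ only at the origin when $c_1,c_2$ are general, so it has dimension at most $n$. The Jacobian matrix of $(f_0,\dots,f_d)$ therefore has full rank outside a set of dimension at most $n+d$, and $\{f_{\bu,\bv}=0\}$ has dimension $2n-d-1$. Hence the part of $\{E=0\}$ with $q=0$ has dimension $2n-2$. The part with $q\neq0$ and $\bu\wedge\bv=0$ has dimension at most $n+4$.

It follows that $\{E=0\}$ is a complete intersection of dimension $2n+1$, in which the complement of the smooth open set $\T$ has codimension at least two. It is thus normal, and every regular function on $\T$ is the restriction of a polynomial. Under the centre of $\Gamma$, a monomial of degrees $i,j,m$ in $(\bu,\bv),q,h$ has the weight corresponding to
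\[
\frac i2\,\mathsf L+j\,\mathsf Q+\frac m2\,(d\mathsf L-2\mathsf Q).
\]
All these classes lie in the stated cone.
\end{proof}

The lemma gives $\beta(Y)=1$. Together with \eqref{eq:K}, it also gives
\[
\alpha(Y)=\int_0^\infty\!\int_0^{dl/2}\exp\big(-(n-d)l+(d-4)k\big)\dd k\dd l=\frac d{(n-d)(2n-d(d-2))},
\]
which is the constant in Theorem~\ref{thm:manin}.

\end{document}
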